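# Sensitivity to shape imperfections of axially compressed cylindrical shells in three dimensional nonlinear elasticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Axially compressed circular cylindrical shells buckle well below the classical load $\lambda_c(h)\sim h$, where $h$ is the thickness. The accepted explanation is Koiter's theory of sensitivity to shape imperfections, which rests on reduced shell equations and expansions in a few modes. We prove this sensitivity in three dimensional nonlinear elasticity, uniformly in $h$, for a shell compressed between frictionless plates. For every imperfection of size $\epsilon$ in an explicit norm, with no rotational symmetry assumed, the buckling load is at least $\lambda_c(1-C\sqrt\epsilon-Ch^{1/4})$. Koiter's sinusoidal imperfection attains the square root, and we compute its exact coefficient. Larger imperfections change the scaling. Every smooth nonconstant axisymmetric imperfection of fixed small amplitude lowers the load to at most $Ch^{4/3}$. Every exponent in $(1,2]$, including $3/2$, is realized by imperfections that are arbitrarily small in $C^\infty$.

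## 1 Introduction

A thin cylinder carries a large axial load for its weight, but it fails suddenly and at a load that is hard to predict. For a circular shell of radius one, thickness $h$ and Poisson ratio $\nu$, the classical critical strain is
$$\lambda_c(h)=\frac{h}{\sqrt{3(1-\nu^2)}}.\tag{1.1}$$
Measured loads are a fraction of this value and follow roughly the law $h^{3/2}$ [19]. Koiter [12, 13] attributed the loss to small errors of shape. He found that an imperfection of amplitude $\xi h$ can remove a fraction of order $\sqrt\xi$ of the load. That calculation and its successors use two dimensional shell equations, together with finite mode expansions or numerics; see [2, 11], and [18] for recent computations. The number of nearly critical modes tends to infinity as $h\to0$, so bifurcation theory at fixed $h$ gives no uniform estimate.

A rigorous three dimensional theory of buckling was developed by Grabovsky and Truskinovsky [8]. With it, Grabovsky and Harutyunyan proved (1.1) for the perfect shell [6], and showed that a twist in the load changes the exponent to $5/4$ [7]. They argued heuristically in [7] that shape imperfections should also change the exponent, to $3/2$, and left the analysis of imperfect shells open. Harutyunyan and Rodrigues [10] treated noncircular cross sections. They obtained the order $h$ for positive curvature, and bounds between $h^{8/5}$ and $h^{3/2}$ when the curvature has quadratic zeros. All of these shells are exact cylinders, and in [10] the drop requires a change of curvature of order one. Once the shape varies along the axis, the state before buckling is no longer explicit, and even its existence up to the relevant load has to be proved.

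In this work we treat such shapes and obtain three results.

1. A safe load that is valid for all small imperfections (Theorem 3.1).
2. The exact first correction to (1.1) for Koiter's imperfection, which shows that this safe load is sharp (Theorem 3.2).
3. The amplitude at which the exponent of $h$ changes, and the exponents that occur beyond it, for smooth axisymmetric imperfections (Theorem 3.3).

The main obstacle comes from long waves. For them the quadratic part of the strain is much larger than the strain itself, and a direct implicit function argument loses powers of $h$. We remove the large part by a nonlinear change of variables, in the spirit of the normal forms of Shatah [16]. What remains is controlled by the determinant structure of the von Kármán–Donnell nonlinearity. In the new variables the three dimensional energy is analytic on a ball whose radius does not depend on $h$. Monneau [15] earlier constructed three dimensional equilibria of periodic plates by an implicit function argument.

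Several ingredients are classical at the level of shell theory. The reduction to a cubic form on the critical modes is Koiter's. Budiansky and Hutchinson [2] examined bifurcation into all modes for his imperfection, and we claim no priority, within shell theory, for the role of long waves in Theorem 3.2. The exponents $4/3$ and $2$ appear in the asymptotic theory of negatively curved shells of revolution [17], and $4/3$ is the Korn exponent for negative curvature [9]. The bendings in Section 4.9 go back to Cohn-Vossen [3].

Section 2 defines the buckling load, Section 3 states the results, and Section 4 contains the proofs.

## 2 Buckling of slender structures

We use the energy criterion of [7, 8]. Since the trivial branch is not known in advance, its existence becomes part of the definition of the buckling load.

### 2.1 Loading, deformation, energy

Let $\Omega\subset\{0<z<L\}$ be a bounded Lipschitz domain with flat end faces in the planes $z=0$ and $z=L$. The energy of a Lipschitz deformation $y$ is $\mathcal E(y)=\int_\Omega W(\nabla y)$. We assume:

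- **(P1)** $W$ is $C^2$ on $\{\det F>0\}$ and real analytic near $I$, with $W(I)=0$ and $W_F(I)=0$.
- **(P2)** $W(RF)=W(FR)=W(F)$ for all $R\in SO(3)$.
- **(P3)** $\mathbb L=W_{FF}(I)$ is positive definite on symmetric matrices.

Let $E$ and $\nu$ be the Young modulus and Poisson ratio of $\mathbb L$. Near $SO(3)$ we have $W(F)=\Psi(\mathsf E)$, where $\mathsf E=\frac12(F^TF-I)$ and $\Psi$ is analytic and isotropic, with $\Psi''(0)=\mathbb L$. Writing $S=\Psi'(\mathsf E)$, we have $W_F=FS$ and
$$\delta^2\mathcal E(y;\phi)=\int_\Omega \Psi''(\mathsf E)\big[\mathrm{sym}(\nabla y^T\nabla\phi)\big]^2+S:\nabla\phi^T\nabla\phi .\tag{2.1}$$

The body is compressed between frictionless plates:
$$y_z=0\ \text{ on the bottom},\qquad y_z=(1-\lambda)L\ \text{ on the top}.\tag{2.2}$$
The variations form the space $V_h$ of all $\phi\in H^1(\Omega;\mathbb R^3)$ with $\phi_z=0$ on both end faces. An *equilibrium* satisfies (2.2) and $\int W_F(\nabla y):\nabla\phi=0$ for all $\phi\in V_h$.

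For an exact cylinder, the implicit function theorem gives the homogeneous equilibrium
$$\nabla y=\mathrm{diag}(1+a,1+a,1-\lambda),\qquad a=\nu\lambda+O(\lambda^2);\tag{2.3}$$
see [10, Lemma 4.1].

### 2.2 The trivial branch and the buckling load

The problem is invariant under horizontal rigid motions. At any equilibrium, the three *rigid fields* $e_x$, $e_y$, $e_z\times y$ therefore lie in the kernel of the second variation.

**Definition 2.1.** An equilibrium is *stable* if its second variation is $H^1$-coercive on a closed subspace of $V_h$ of codimension three. The *buckling load* is the supremum of all $\lambda_1$ for which there is a path of stable equilibria $y_\lambda$, $0\le\lambda\le\lambda_1$, continuous in $W^{1,\infty}$, with $y_0(x)=x$.

This definition covers both bifurcation points and limit points.

**Lemma 2.2.** *Let $\bar y_\lambda$, $0\le\lambda\le\lambda_1$, be a continuous path of equilibria with $\bar y_0(x)=x$. If the second variation at $\bar y_{\lambda_1}$ takes a negative value, then the buckling load is at most $\lambda_1$.*

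*Proof.* Suppose that a stable path $y_\lambda$ reaches $\lambda_1$. The set of $\lambda$ for which $\bar y_\lambda$ and $y_\lambda$ differ by a horizontal rigid motion is closed and contains $0$.

It is also open. At a point of this set, the subspace of Definition 2.1 is complementary to the rigid fields. For nearby $\lambda$ we can thus move $\bar y_\lambda$ rigidly so that $\phi=\bar y_\lambda-y_\lambda$ lies in that subspace and is small in $W^{1,\infty}$. Subtracting the equilibrium equations gives
$$0=\int_0^1\delta^2\mathcal E(y_\lambda+s\phi;\phi)\,ds\ge c\|\phi\|_{H^1}^2 .$$
Hence $\bar y_{\lambda_1}$ is stable, and its second variation is nonnegative. This is a contradiction. ∎

## 3 Problem setting and main results

An *imperfection* is a function $\rho(\theta,z)$ on $\mathbb T=(\mathbb R/2\pi\mathbb Z)\times(\mathbb R/2L\mathbb Z)$ that is even in $z$; that is, a cosine series on $[0,L]$. The imperfect mid-surface is $Y_\rho=(1+\rho)e_r+ze_z$, with outer unit normal $\mathbf d$. The stress free shell is the image of
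$$\Theta(\theta,z,t)=Y_\rho+t\mathbf d,\qquad 0<z<L,\quad |t|<h/2 .$$
We denote its buckling load by $\lambda(h,\rho)$.

For frequencies $k=(n,m)\in\mathbb Z\times\frac\pi L\mathbb Z$, put
$$p(k)^2=|k|^2+h^{-1/2}(1+|m|),\qquad \|\rho\|_h=\sum_k(1+h|k|)\,p(k)^2|\hat\rho(k)|.\tag{3.1}$$
This norm measures the curvature of $\rho$, together with its amplitude and axial slope divided by $\sqrt h$. For example:

- A dent $\rho=\xi h\,\varphi\big(\theta/\sqrt h,(z-L/2)/\sqrt h\big)$ with $\varphi\in C_c^\infty$ has $\|\rho\|_h\le C_\varphi\xi$.
- Any smooth imperfection has $\|\rho\|_h\le Ch^{-1/2}\|\rho\|_{C^5(\mathbb T)}$.

**Theorem 3.1.** *There are $C,h_0>0$, depending only on $W$ and $L$, such that for all $h\le h_0$ and all imperfections with $\|\rho\|_h\le1$,*
$$\lambda(h,\rho)\ge\lambda_c(h)\Big(1-C\|\rho\|_h^{1/2}-Ch^{1/4}\Big).$$

Let $m_*=(12(1-\nu^2))^{1/4}h^{-1/2}$, so that $\lambda_c=2/m_*^2$. Let $m_0$ be a point of $\frac\pi L\mathbb Z$ nearest to $m_*$.

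**Theorem 3.2.** *As $\xi\to0^+$, uniformly in $h\le\xi^4$,*
$$\lambda(h,\xi h\cos m_0z)=\lambda_c(h)\Big(1-(K+o(1))\sqrt\xi\Big),\qquad K=\Big(\frac{27(1-\nu^2)}{2}\Big)^{1/4}.$$

Since $\|\xi h\cos m_0z\|_h\sim\xi$, the two theorems determine the effect of the worst imperfection. For small $\epsilon$ and $h\le c\epsilon^4$,
$$c\sqrt\epsilon\ \le\ 1-\inf_{\|\rho\|_h\le\epsilon}\frac{\lambda(h,\rho)}{\lambda_c(h)}\ \le\ C\sqrt\epsilon .\tag{3.2}$$

The square buckling mode used by Koiter gives the smaller coefficient $2^{-1/4}K$. The coefficient $K$ is attained by a long wave with $n\sim h^{-1/4}$, accompanied by two short waves. This is the wave number that realizes the Korn constant $h^{3/2}$ in [5].

**Theorem 3.3.** *Let $f(z)$ be smooth, even, $2L$-periodic and nonconstant. There are $c,C,\mu_0,h_0>0$, depending only on $W$, $L$ and $f$, such that the following hold for $h\le h_0$.*

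*(i) If $0\le\mu\le\mu_0$, then $\lambda(h,\mu f)\ge c\,h^2/(h+\mu^2)$.*

*(ii) If $C\sqrt h\le\mu\le\mu_0$, then $\lambda(h,\mu f)\le C\,h^{4/3}\mu^{-2/3}$.*

*(iii) There are amplitudes $\mu_n\sim n^{-2}$, defined for all large $n$ and independent of $h$, such that $\lambda(h,\mu_nf)\sim h^2/\mu_n^2$ whenever $\mu_n\ge C\sqrt h$.*

Thus $\lambda(h,\mu f)/h\to0$ exactly when $\mu/\sqrt h\to\infty$, that is, when $\|\mu f\|_h\to\infty$. Taking $n\sim h^{-(2-s)/4}$ in (iii) gives $\lambda\sim h^s$ for any $s\in(1,2]$.

| Imperfection | Buckling load |
|---|---|
| any shape, $\lVert\rho\rVert_h=\epsilon$ small | at least $\lambda_c(1-C\sqrt\epsilon-Ch^{1/4})$ |
| $\xi h\cos m_0z$ | $\lambda_c(1-(K+o(1))\sqrt\xi)$ |
| $\mu f(z)$, $\mu$ small and fixed | between $ch^2$ and $Ch^{4/3}$ |
| $\mu_nf(z)$, $\mu_n\sim h^{1/4}$ | of order $h^{3/2}$ |

**Remark 3.4.** Theorem 3.3 confirms the prediction of [7] that small shape imperfections change the exponent. It also shows that, under (2.2), the value $3/2$ is neither universal nor the worst case. We do not treat clamped ends, nor nonaxisymmetric imperfections with large $\|\rho\|_h$, such as dents of fixed size. In particular, we do not explain why experiments favor $3/2$. Part (iii) uses the freedom of the ends to slide, whereas the destabilizing variations in (ii) vanish near the ends.

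## 4 Proof of the main results

We extend all fields by reflection in the end planes. Vertical components of displacements are then odd in $z$, and the other components are even; we call this *parity*. The symbol $\langle\cdot\rangle$ denotes an average, and $\|f\|^2=\langle|f|^2\rangle$. Constants depend only on $W$ and $L$, and in Sections 4.7–4.9 also on $f$. The thickness is always small. Indices $1,2,3$ refer to $\theta,z,t$, and $2\times2$ matrices are placed in the upper left corner of $3\times3$ matrices.

### 4.1 Function spaces

In Sections 4.1–4.6 we assume $0\le\lambda\le\lambda_c$. We write
$$\lambda=(1-\delta)\lambda_c,\qquad t=h\tau,\quad\tau\in J=(-\tfrac12,\tfrac12),\qquad\nabla_h=(h\partial_1,h\partial_2,\partial_\tau).$$
The letter $p$ also denotes the Fourier multiplier $p(k)$. Note that
$$p\ge h^{-1/4},\qquad|k|\le p,\qquad|m|\le h^{1/2}p^2.\tag{4.1}$$
We divide the frequencies into three types.

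- **Type I:** either $m\ne0$ and $|k|^2\ge m_*|m|/2$, or $m=0$ and $|n|>h^{-1/4}$. Here $p^2\lesssim|k|^2$.
- **Type II:** $m\neq0$ and $|k|^2<m_*|m|/2$. Here $hp^4\lesssim m^2$.
- **Type III:** $m=0$ and $|n|\le h^{-1/4}$. Here $p^2\le2h^{-1/2}$.

For a field $X=(v,u,w)$ on $\mathbb T$, with circumferential, axial and normal components, set
$$\gamma(X)=\mathrm{sym}\nabla(v,u)+w\,e_1\otimes e_1 .$$
With $k^\perp=(-m,n)$ we have
$$k^\perp\cdot\hat\gamma\,k^\perp=m^2\hat w.\tag{4.2}$$

Let $c_0$ be a small constant, fixed in Lemma 4.4. Let $\mathcal H$ be the space of triples $U=(\tilde X,\tilde\kappa,\chi)$, respecting parity, in which:

- $\tilde X=(\tilde v,\tilde u,\tilde w)$ is a trigonometric polynomial with frequencies $h|k|\le c_0$, and $\tilde v$ has no frequencies of type III;
- $\tilde\kappa(\theta)$ is a trigonometric polynomial with frequencies $2\le|n|\le h^{-1/4}$;
- $\chi\in H^1(\mathbb T\times J;\mathbb R^3)$ satisfies $\int_J\hat\chi(k)\,d\tau=0$ whenever $h|k|\le c_0$.

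We also use the norm
$$\|g\|_{\mathcal A}=\sum_k\Big((1+h|k|)\|\hat g(k)\|_{L^2(J)}+\|\partial_\tau\hat g(k)\|_{L^2(J)}\Big).$$
Since $H^1(J)\subset L^\infty(J)$, the space $\mathcal A$ is a Banach algebra contained in $L^\infty$, with constants independent of $h$. Put
$$\mathbf c(U)=\big(h^{-1}\gamma(\tilde X),\,p^2\tilde w,\,\tilde\kappa,\,\chi,\,\nabla_h\chi\big),\qquad\|U\|=\|\mathbf c(U)\|,\qquad\|U\|_{\mathcal A}=\|\mathbf c(U)\|_{\mathcal A}.$$
Linear functionals on $\mathcal H$ will be written as $\phi\mapsto\langle\mathbf g\cdot\mathbf c(\phi)\rangle$ and measured by $\|\mathbf g\|_{\mathcal A}$.

Let $\mathbf f=(h^{-1}\gamma(\tilde X),p^2\tilde w,\tilde\kappa,p^2\rho)$. A *bounded series* is a map $\Phi(\mathbf f)=\sum_{j\ge0}\Phi_j$, where $\Phi_0$ is a constant and
$$\hat\Phi_j(k)=\sum_{k_1+\dots+k_j=k}\sigma_j(k_1,\dots,k_j)\big[\hat{\mathbf f}(k_1),\dots,\hat{\mathbf f}(k_j)\big],\qquad|\sigma_j|\le C^{j+1}.$$
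The symbols may depend on $h$ and $\lambda$, but $C$ may not.

By the method of majorants, this class is closed under products and bounded Fourier multipliers. A bounded series without constant term can be substituted into an analytic function or into another bounded series. If $\Phi^0$ has no constant term and $\Xi$ starts at degree two, then the equation $\Phi=\Phi^0+\Xi(\Phi,\mathbf f)$ has a unique solution without constant term in the class.

For a field on $\mathbb T$, the symbol $\mathcal O(M)$ means $M$ times a bounded series. For a field on $\mathbb T\times J$, it means $M\,H(\Phi,\tau,\chi,\nabla_h\chi)$. Here $\Phi$ is a bounded series without constant term, and $H$ is holomorphic and uniformly bounded on a fixed neighborhood of $\{0\}\times\bar J\times\{0\}$.

**Lemma 4.1.** *Let $\mathcal R(U,\rho)=\langle\mathcal O(1)\rangle$. On a complex ball $\|U\|_{\mathcal A}+\|\rho\|_h<r_0$, with $r_0$ independent of $h$ and $\lambda$, we have $D_U\mathcal R[\phi]=\langle\mathbf g\cdot\mathbf c(\phi)\rangle$. The map $\mathbf g(U,\rho)\in\mathcal A$ is holomorphic and uniformly bounded. Moreover, $D_U\mathbf g$ is a holomorphic, uniformly bounded family of operators from $\mathcal H$ to $L^2$.*

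*Proof.* The weight $1+h|k|$ is submultiplicative. By Young's inequality, a $j$-linear multiplier with bounded symbol maps $\mathcal A^j$ to $\mathcal A$, and $\mathcal A^{j-1}\times L^2$ to $L^2$. Its transposes are multipliers with the same bound. By the chain rule, $\mathbf g$ is built from such operators, averages over $J$, and analytic functions of elements of $\mathcal A$. ∎

Cauchy's estimates then control all Taylor remainders of $\mathbf g$ and $D_U\mathbf g$.

### 4.2 Coordinates in the space of deformations

We now associate a deformation with each small $U$.

**The cross section.** Let $\kappa$ be $\tilde\kappa$ plus two modes $n=\pm1$, and let $\vartheta$ be the primitive of $\kappa$ with mean zero. The plane curve $\alpha$ with $\alpha'(\theta)=e_\theta(\theta+\vartheta(\theta))$ has curvature $1+\kappa$. It closes if
$$\int_0^{2\pi}e^{\pm i(\theta+\vartheta)}d\theta=0 .$$
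These two equations express the added modes as bounded series in $\kappa$ that start at degree two. They therefore determine $\kappa=\mathcal O(1)$, with linear part $\tilde\kappa$ and frequencies of type III. In particular $\kappa'=\mathcal O(h^{-1/4})$.

We normalize $\int\alpha=0$. Let $R(\theta)$ be the rotation whose columns are $e_\theta,e_z,e_r$, evaluated at the angle $\theta+\vartheta$.

**The corrector.** Given $w$, put $\bar w=w+\rho$ and
$$G=\tfrac12(\nabla\bar w\otimes\nabla\bar w-\nabla\rho\otimes\nabla\rho)+\kappa\bar w\,e_1\otimes e_1 .$$
We define a vector field $q$ and a tensor field $\Gamma$, both linear in $G$, such that
$$G+\gamma(q)=\Gamma.\tag{4.3}$$
Write $g=\hat G(k)$. If $m=0$, then $g_{12}=0$ by parity, and we delete this entry. Set:

- for type I, $\ \hat\Gamma=|k|^{-4}(k^\perp\cdot gk^\perp)\,k^\perp\otimes k^\perp$ and $\hat q_3=0$;
- for type II, $\ \hat\Gamma=0$;
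- for type III, $\ \hat\Gamma=g_{22}\,e_2\otimes e_2$ and $\hat q=(0,0,-g_{11})$.

In the first two cases, (4.3) determines $\hat q$ uniquely.

**Lemma 4.2.** *The equation $X=\tilde X+q$ determines $X=(v,u,w)$ as a power series in $\mathbf f$, and*
$$\begin{gathered}p^2w,\ \nabla^2X=\mathcal O(1),\qquad\partial_1w=\mathcal O(h^{1/4}),\qquad w,\ \partial_2w,\ \partial_1v=\mathcal O(h^{1/2}),\\ v,\ u,\ \partial_2v,\ \partial_1u=\mathcal O(h^{3/4}),\qquad\partial_2u,\ \Gamma=\mathcal O(h).\end{gathered}\tag{4.4}$$
*The bounds for $w$ also hold for $\rho$. Both $q$ and $\Gamma$ start at degree two.*

*Proof.* Suppose that $k+k'+k''=0$, ordered so that $p\le p'\le p''$. By (4.1),
$$|k\wedge k'|\le|n||m'|+|m||n'|\le2h^{1/2}p\,p'p''.\tag{4.5}$$
Both ends of this inequality are symmetric in the three frequencies, so the ordering is immaterial.

Regard $G$ as a bilinear multiplier in $p^2w$, $p^2\rho$ and $\kappa$. At the output frequency $k=k'+k''$, its symbols are constant multiples of
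$$g=\frac{\mathrm{sym}(k'\otimes k'')}{p'^2p''^2}\qquad\text{or}\qquad g=\frac{e_1\otimes e_1}{p''^2},$$
where $k'$ is of type III in the second case. By (4.1), both satisfy
$$|g_{11}|\lesssim h^{1/2},\qquad|g_{12}|\lesssim h^{3/4},\qquad|g_{22}|\lesssim h,\qquad|k||g|\lesssim1.\tag{4.6}$$
The essential additional bound is
$$|k^\perp\cdot gk^\perp|\lesssim h\,p(k)^2.\tag{4.7}$$
For the first symbol, the left side equals $(k'\wedge k'')^2/(p'p'')^2$, and (4.5) applies. For the second, it equals $m^2/p''^2$ with $m=m''$, and (4.1) applies.

It follows that the symbols of $h^{-1}\Gamma$ and $p^2q_3$ are bounded:

- For type I, use (4.7) and $p^2\lesssim|k|^2$.
- For type II, (4.2) gives $m^2\hat q_3=-k^\perp\cdot gk^\perp$. Use (4.7) and $hp^4\lesssim m^2$.
- For type III, use (4.6).

Hence $p^2w=p^2\tilde w+p^2q_3$ can be solved in the class of bounded series. Also $|\hat\Gamma|\le|g|$, so the symbol of $\gamma(q)=\Gamma-G$ satisfies (4.6). So does the symbol of $\gamma(\tilde X)$, since $h|k|\le c_0$ there.

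It remains to check a statement about a single Fourier coefficient. Suppose that $p^2|\hat w|\lesssim1$, that $\hat\gamma(X)$ satisfies (4.6), that $\hat u=0$ if $m=0$, and that $\hat v=0$ for type III. The bounds on $w$ follow from (4.1). The diagonal entries of $\hat\gamma$ give $|n\hat v|\lesssim h^{1/2}$ and $|m\hat u|\lesssim h$.

The numbers $m\hat v$ and $n\hat u$ thus have sum $O(h^{3/4})$ and product $O(h^{3/2})$, so each is $O(h^{3/4})$. This bounds $\hat u$, and it bounds $\hat v$ when $m\ne0$. If $m=0$ and $|n|>h^{-1/4}$, we use the bound on $n\hat v$ instead. Finally, $|k|^2|(\hat v,\hat u)|\lesssim|k|(|\hat\gamma|+|\hat w|)\lesssim1$. ∎

**The deformation.** With $a$ as in (2.3), define $\lambda'$ by $(1+a)(1-\lambda')=1-\lambda$. Set
$$Y=\alpha+(1-\lambda')ze_z+R\,(v,u,\bar w),\qquad y(U)\circ\Theta=(1+a)\big(Y+R\,(h\tau d+h^2\chi)\big),\tag{4.8}$$
where $Rd$ is the outer unit normal of $Y$. By parity, $y(U)$ satisfies (2.2). For $U=0$ it is the identity when $\lambda=0$, and it is the equilibrium (2.3) when $\rho=0$.

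### 4.3 The energy

Define
$$\Lambda=h^{-1}\big(\gamma(\tilde X)+\Gamma\big)+Z\,e_1\otimes e_1+\tau\big(\kappa\,e_1\otimes e_1-\nabla^2w\big)+\mathrm{sym}\nabla_h\chi,$$
where
$$hZ=\tfrac12\big((1+\kappa)\bar w+\partial_1v\big)^2-\tfrac12\rho^2-(1+\kappa)\,v\,\partial_1\bar w .$$
By (4.4), $\Lambda=\mathcal O(1)$. Its linear part is
$$\Lambda_1(U)=h^{-1}\gamma(\tilde X)+\tau\big(\tilde\kappa\,e_1\otimes e_1-\nabla^2\tilde w\big)+\mathrm{sym}\nabla_h\chi .$$

**Lemma 4.3.** *The functional $\mathcal F=\mathcal E(y(U))/(2\pi Lh^3)$ satisfies*
$$\mathcal F=\mathrm{const}+\mathcal M+\langle\mathcal O(h^{1/4})\rangle,\qquad\mathcal M=\frac12\langle\mathbb L\Lambda:\Lambda\rangle-\frac{E\lambda}{2h^2}\big\langle(\partial_2w)^2+2\,\partial_2w\,\partial_2\rho\big\rangle .$$

*Proof.* In the frame $R$, differentiation becomes
$$\mathsf D_1g=\partial_1g+(1+\kappa)(g_3,0,-g_1),\qquad\mathsf D_2g=\partial_2g .$$
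The tangent vectors of $Y$ have components
$$\mathbf a_1=\big(1+(1+\kappa)\bar w+\partial_1v,\ \partial_1u,\ \partial_1\bar w-(1+\kappa)v\big),\qquad\mathbf a_2=\big(\partial_2v,\ 1-\lambda'+\partial_2u,\ \partial_2\bar w\big).$$
A superscript $0$ will denote values at $U=0$, $\lambda=0$. Multiplying out and using (4.4), we find
$$\tfrac12\big(\mathbf a_i\cdot\mathbf a_j-\mathbf a^0_i\cdot\mathbf a^0_j\big)_{ij}=-\lambda'e_2\otimes e_2+\gamma(X)+G+hZ\,e_1\otimes e_1+\mathcal O(h^{5/4}).$$
By (4.3), $\gamma(X)+G=\gamma(\tilde X)+\Gamma$.

Next, $d=e_3+\mathcal O(h^{1/4})$. Using $\kappa'=\mathcal O(h^{-1/4})$,
$$\mathsf D_j\mathbf a_i=\partial_i\partial_j(v,u,\bar w)-\delta_{i1}\delta_{j1}(1+\kappa)e_3+\mathcal O(h^{1/4}).$$
Therefore $\mathsf D_jd=\mathcal O(1)$, and
$$(\mathbf a_i\cdot\mathsf D_jd)_{ij}=-(d\cdot\mathsf D_j\mathbf a_i)_{ij}=(1+\kappa)\,e_1\otimes e_1-\nabla^2\bar w+\mathcal O(h^{1/4}).$$

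The gradient of (4.8) in the variables $(\theta,z,t)$ is $(1+a)RF$. The columns of $F$ are $\mathbf a_i+h\tau\mathsf D_id+h^2\mathsf D_i\chi$ for $i=1,2$, and $d+h\partial_\tau\chi$. Let $C_0=(F^0)^TF^0=I+\mathcal O(h^{1/2})$. Since $d\cdot\mathbf a_i=d\cdot\mathsf D_id=0$, we obtain
$$\tfrac12(F^TF-C_0)=h\Lambda-\lambda'e_2\otimes e_2+\mathcal O(h^{5/4}).\tag{4.9}$$

By isotropy, the energy per unit coordinate volume is $\Psi(\mathsf E)\sqrt{\det C_0}$, where
$$\mathsf E=\tfrac12C_0^{-1/2}\big((1+a)^2F^TF-C_0\big)C_0^{-1/2}=h\Lambda+\lambda\big(\nu I-(1+\nu)e_2\otimes e_2\big)+\mathcal O(h^{5/4}).$$
To conclude, expand $\Psi$ to second order and use
$$\mathbb L\big(\nu I-(1+\nu)e_2\otimes e_2\big)=-E\,e_2\otimes e_2,\qquad h\langle\Lambda_{22}\rangle=\langle G_{22}\rangle .\qquad∎$$

Let $\psi$ denote the $\tilde w$-component of $\phi\in\mathcal H$. The quadratic part of $\mathcal M$ defines the forms
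$$B_\lambda(U,\phi)=\langle\mathbb L\Lambda_1(U):\Lambda_1(\phi)\rangle-\frac{E\lambda}{h^2}\langle\partial_2\tilde w\,\partial_2\psi\rangle,\qquad\ell(\phi)=\frac{E\lambda}{h^2}\langle\partial_2\rho\,\partial_2\psi\rangle .$$
Write $D_U\mathcal F=B_\lambda(U,\cdot)-\ell-N(U)$. By (2.3), $D_U\mathcal F$ vanishes at $U=0$, $\rho=0$. Lemmas 4.1 and 4.3 therefore give, with $\epsilon=\|\rho\|_h$ and $\varrho=\|U\|_{\mathcal A}+\epsilon$,
$$\|\ell\|_{\mathcal A}\lesssim\epsilon,\qquad\|N(U)\|_{\mathcal A}\lesssim\varrho(\varrho+h^{1/4}),\qquad\|DN(U)\|\lesssim\varrho+h^{1/4}.\tag{4.10}$$
The last bound holds both in the $\mathcal A$ norms and in the $L^2$ norms.

### 4.4 Korn's inequalities: Ansatz free lower bounds

The forms $B_\lambda$ are diagonal in the frequency.

**Lemma 4.4.** *If $c_0$ is small enough, the following hold.*

*(i) $\|\Lambda_1(U)\|\sim\|U\|$.*

*(ii) $B_\lambda(U,U)\ge(\delta-Ch^{1/4})B_0(U,U)$.*

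*(iii) If $\delta\ge2Ch^{1/4}$, the solution of $B_\lambda(U,\phi)=\langle\mathbf g\cdot\mathbf c(\phi)\rangle$ satisfies $\|U\|_{\mathcal A}\lesssim\delta^{-1}\|\mathbf g\|_{\mathcal A}$.*

*Proof.* We work at one frequency, with norms in $L^2(J)$, and omit the tildes.

(i) Let $h|k|\le c_0$. The third column of $\hat\Lambda_1$ gives
$$\|\partial_\tau\hat\chi\|\le2\|\hat\Lambda_1\|+Cc_0\|\hat\chi\|.$$
Since $\hat\chi$ has mean zero, $\|\hat\chi\|_{H^1(J)}\lesssim\|\hat\Lambda_1\|$ for small $c_0$. The remaining entries then control $h^{-1}|\hat\gamma|$ and $|\hat\kappa\,e_1\otimes e_1+\hat w\,k\otimes k|$.

If $m\ne0$, then $\hat\kappa=0$, and (4.2) gives
$$h^{-1/2}|m||\hat w|\le|k|^2|\hat w|+h^{-1}|\hat\gamma|,$$
which bounds $p^2|\hat w|$. If $m=0$ and $k$ is of type I, then $\hat\kappa=0$ and $p^2\le2|k|^2$. For type III we have $\hat w=\hat\gamma_{11}$, which bounds first $p^2|\hat w|$ and then $\hat\kappa$.

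If $h|k|>c_0$, only $\chi$ is present. Korn's second inequality on the unit cube, applied to $e^{ihk\cdot x}\hat\chi(\tau)$, gives
$$\|\nabla_h\hat\chi\|\lesssim\|\mathrm{sym}\nabla_h\hat\chi\|+\|\hat\chi\|.$$
For large $h|k|$ the last term is absorbed by the left side. For $c_0\le h|k|\le C$ it is removed by compactness, since no nonzero infinitesimal rigid motion has this form.

(ii) If $|k|>h^{-3/4}$, the load term is $O(h^{1/2})\|U\|^2$. At the other frequencies, replace $\nabla_h\chi$ by $\partial_\tau\chi\otimes e_3$ in $\Lambda_1$, and call the resulting form $B'_\lambda$. Then
$$|B'_\lambda(U,U)-B_\lambda(U,U)|\lesssim h^{1/4}\|U\|^2.$$

Fix $\hat w$ at such a frequency with $m\neq0$, and minimize $B'_0$ over the other components. We call the minimizer a *relaxed mode*. Minimizing over $\chi$ produces plane stress. By (4.2), minimizing over $\hat v,\hat u$ produces the uniaxial mean stress
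$$\frac Eh\,\frac{m^2\hat w}{|k|^4}\,k^\perp\otimes k^\perp.\tag{4.11}$$
The minimum is
$$E\Big(\frac{|k|^4}{12(1-\nu^2)}+\frac{m^4}{h^2|k|^4}\Big)|\hat w|^2 .$$
With $\beta(k)=m_*^2m^2/|k|^4$, the value of $B_\lambda'$ on a relaxed mode is thus
$$\frac{E\lambda_c}{h^2}\Big(\delta+\frac{(\beta-1)^2}{2\beta}\Big)m^2|\hat w|^2.\tag{4.12}$$
In particular the load term is at most $(1-\delta)B_0'$, which proves (ii). The set $\beta=1$ is Koiter's circle.

(iii) By (i) and (ii), $\|\hat{\mathbf c}(U)\|\lesssim\delta^{-1}\|\hat{\mathbf g}\|$ at each frequency. It remains to bound $\partial_\tau^2\hat\chi$.

Let $g_0,g_1$ be the components of $\mathbf g$ paired with $\chi$ and $\nabla_h\chi$, and put $T=\mathbb L\hat\Lambda_1-\hat g_1$. Varying $\chi$ gives
$$\partial_\tau(Te_3)=-ihTk-\hat g_0+\mathrm{const},\qquad Te_3=0\ \text{ on }\partial J .$$
By the boundary condition, the constant is minus the mean of the other two terms. The map $b\mapsto\mathbb L(b\otimes e_3)e_3$ is invertible, so
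$$\|\partial_\tau^2\hat\chi\|\lesssim(1+h|k|)\big(\|\hat{\mathbf c}(U)\|+\|\hat{\mathbf g}\|\big)+\|\partial_\tau\hat{\mathbf g}\|.$$
Summing over $k$ proves (iii). ∎

### 4.5 The trivial branch: proof of Theorem 3.1

We first check that the coordinates (4.8) miss no variation.

**Lemma 4.5.** *Let $\|U\|_{\mathcal A}+\|\rho\|_h$ be less than a small constant, and let $D_U\mathcal F=0$. Then $y(U)$ is an equilibrium. It is stable if $D_U^2\mathcal F$ is coercive on $\mathcal H$. Its second variation takes a negative value if $D^2_U\mathcal F$ does.*

*Proof.* We claim that $(\phi,\mathbf r)\mapsto Dy(U)\phi+\mathbf r$ is an isomorphism from $\mathcal H\times\{\text{rigid fields}\}$ onto $V_h$.

Let $j_0$ be the dimension of the space of vector trigonometric polynomials with the right parity and with $h|k|\le c_0$. The $\chi$-variations are mapped isomorphically onto a closed subspace of codimension $j_0$. With $j_1=\lfloor h^{-1/4}\rfloor$, the remaining variables span a space of dimension
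$$\big(j_0-(2j_1+1)\big)+2(j_1-1)+3=j_0 .$$
So the map is Fredholm of index zero.

If $Dy(U)\phi$ is a rigid field, the derivative of $F^TF$ in the direction $\phi$ vanishes. By (4.9), this derivative equals $2h\Lambda_1(\phi)$ up to an error $O\big(h(\varrho+h^{1/4})\|\phi\|\big)$ in $L^2$. Lemma 4.4(i) forces $\phi=0$, and the claim follows.

The first variation of $\mathcal E$ vanishes on rigid fields, and hence on all of $V_h$. Consequently $2\pi Lh^3D_U^2\mathcal F[\phi,\phi]=\delta^2\mathcal E(y;Dy(U)\phi)$, which gives the remaining statements. ∎

*Proof of Theorem 3.1.* Let $C_1(\sqrt\epsilon+h^{1/4})\le\delta\le1$. By (4.10) and Lemma 4.4(iii), the map
$$U\mapsto B_\lambda^{-1}\big(\ell+N(U)\big)$$
is a contraction of the ball $\|U\|_{\mathcal A}\le C_2\epsilon/\delta$, provided we choose first $C_2$ and then $C_1$ large. Indeed, its Lipschitz constant is at most
$$\frac C\delta\Big(\frac{C_2\epsilon}{\delta}+\epsilon+h^{1/4}\Big)\le C\Big(\frac{C_2}{C_1^2}+\frac1{C_1}\Big).$$

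The fixed point is continuous in $\lambda$ and vanishes at $\lambda=0$. At the fixed point, the $L^2$ version of (4.10) gives
$$D_U^2\mathcal F[\phi,\phi]\ge\big(c\delta-C(\varrho+h^{1/4})\big)\|\phi\|^2\ge\tfrac c2\,\delta\|\phi\|^2 .$$
By Lemma 4.5, we have constructed a path of stable equilibria up to $\lambda=\lambda_c\big(1-C_1(\sqrt\epsilon+h^{1/4})\big)$. ∎

### 4.6 The buckling load: proof of Theorem 3.2

Put $s=\sqrt\xi$. Then $\|\rho\|_h\sim s^2$ and $h^{1/4}\le s^2$. We consider $Ks/2\le\delta\le1$.

**Step 1: the branch.** Let $U_1$ be the relaxed mode with
$$\tilde w=Ah\cos m_0z,\qquad A=\xi(1-\delta)/\delta .$$
Then $\|U_1\|_{\mathcal A}\lesssim s$. Since $hm_0\lesssim h^{1/2}$ and $\beta(0,m_0)=1+O(h^{1/2})$, formula (4.12) gives $B_\lambda(U_1,\cdot)-\ell=O(h^{1/2}s)$.

We seek $U$ with frequencies in $\{0\}\times m_0\mathbb Z$, a class that $N$ preserves. Let $\Pi$ be the projection onto the frequencies $(0,\pm m_0)$. In this class, $B_\lambda^{-1}$ has norm $O(1/s)$ on the range of $\Pi$. On the kernel of $\Pi$ it has norm $O(1)$, by (4.12) and the proof of Lemma 4.4.

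The equation for $U$ reads
$$U=U_1+B_\lambda^{-1}\big(N_2(U)+N_3(U)\big),$$
where $N_2$ is the quadratic part of $-D_U\mathcal M$ at $\rho=0$. For $\|U\|_{\mathcal A}\lesssim s$, the remainder satisfies $N_3=O(s^3)$ and $DN_3=O(s^2)$. Moreover $\Pi N_2(\Pi U)=0$, because $N_2(\Pi U)$ has only the axial frequencies $0$ and $\pm2m_0$.

Use the norm $\|\Pi U\|_{\mathcal A}+s^{-1/2}\|(1-\Pi)U\|_{\mathcal A}$, and the ball of radius $s^{5/4}$ about $U_1$. The right side of the equation maps this ball to within $O(s^{3/2})$ of $U_1$, with Lipschitz constant $O(s^{1/2})$. We obtain a continuous path of critical points $U=U_1+O(s^{5/4})$ that starts at $U=0$. Along it, for all $\phi\in\mathcal H$,
$$D^2_U\mathcal F[\phi,\phi]=B'_\lambda(\phi,\phi)+\mathcal T[U_1,\phi,\phi]+O(s^{5/4})\|\phi\|^2,\tag{4.13}$$
where $\mathcal T=D_U^3\mathcal M$ at $U=0$, $\rho=0$.

**Step 2: the cubic form.** Fix a small $\eta>0$ and let
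$$\mathcal K=\{k:\ m\neq0,\ |\beta(k)-1|\le\eta\}.$$
These frequencies are of type I and satisfy $|k|\lesssim h^{-1/2}$. Let $\mathcal S$ be the span of the relaxed modes with frequencies in $\mathcal K$. We compute $\mathcal T[U_1,\phi,\phi]$ for $\phi\in\mathcal S$, up to an error $O(h^{1/4}s)\|\phi\|^2$.

The cubic terms that contain $q_3$ or $\kappa$ vanish, since these fields have no frequencies of type I.

The terms that contain $Z$ are part of the error. In each interacting triple, one frequency is $(0,\pm m_0)$, so at least two have $|m|\ge m_0/2$. At least one of these is an argument of $Z$. For such a mode of unit norm, $|\hat w|+|k||\hat v|\lesssim h$ and $|k|\sim h^{-1/2}$. Together with (4.4), this makes the symbol of $Z$ of order $h^{1/4}$.

There remains $h^{-1}\langle\mathbb L\Lambda_1:\Gamma\rangle$. Up to the stated error, the mean stress may be replaced by (4.11). Then $\Gamma$ may be replaced by $G=\frac12\nabla w\otimes\nabla w$, and the cubic term becomes
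$$\frac{E}{2h^2m_*^2}\sum_{k+k'+k''=0}\beta(k)\,(k\wedge k')^2\,\hat w(k)\hat w(k')\hat w(k'').$$

Put $x_k=|m|\hat\psi(k)$ and $k^+=(n,m+m_0)$. Polarizing the cubic term and using (4.12), we get, up to the same error,
$$B'_\lambda(\phi,\phi)+\mathcal T[U_1,\phi,\phi]=\frac{E\lambda_c}{h^2}\bigg[\sum_{k\in\mathcal K}\Big(\delta+\frac{(\beta-1)^2}{2\beta}\Big)|x_k|^2+\frac{Ah}{\lambda_c}\sum_{k,k^+\in\mathcal K}c_k\,\mathrm{Re}\,(x_k\overline{x_{k^+}})\bigg],\tag{4.14}$$
where
$$c_k=\frac{m_0^2}{m_*^2}\big(\beta(0,m_0)+\beta(k)+\beta(k^+)\big)\frac{n^2}{|m|\,|m+m_0|}.$$
We note that $\|\phi\|^2\sim h^{-1}\sum|x_k|^2$ on $\mathcal S$, and that $K^2=3h/(\sqrt2\,\lambda_c)$.

**Step 3: the lower bound.** On $\mathcal K$ we have $n^2+m^2\le(1+\eta)m_*|m|$. In particular $|m|\le(1+\eta)m_*$, so a chain $k,k^+,k^{++},\dots$ in $\mathcal K$ has at most three members.

For two consecutive members, let $|m|\le|m'|$ be the moduli of their axial frequencies. Then $|m'|\ge m_0-|m|$ and $|m'|\ge m_0/2$. Hence
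$$n^2\le|m|\big((1+\eta)m_*-|m|\big)\le(1+C\eta)|m||m'|,$$
and so $0\le c_k\le3+C\eta$. Since
$$|x_1||x_2|+|x_2||x_3|\le\tfrac1{\sqrt2}\big(|x_1|^2+|x_2|^2+|x_3|^2\big),$$
the bracket in (4.14) is at least
$$\big(\delta-(K^2+C\eta)\,\xi/\delta\big)\sum|x_k|^2 .$$

A general $\phi\in\mathcal H$ splits as $\phi^s+\phi^c$, where $\phi^s\in\mathcal S$ and the $\tilde w$-component of $\phi^c$ has no frequencies in $\mathcal K$. The two parts are orthogonal for every $B'_\lambda$. By (4.12), $B_\lambda'(\phi^c,\phi^c)\ge c\eta^2\|\phi^c\|^2$. The terms of $\mathcal T[U_1,\phi,\phi]$ that involve $\phi^c$ are bounded by
$$Cs\|\phi\|\|\phi^c\|\le\tfrac c2\eta^2\|\phi^c\|^2+C\eta^{-2}s^2\|\phi\|^2 .$$
Thus (4.13) is coercive for all $\delta\ge(K+C'\eta)s$, once $s$ is small in terms of $\eta$. Lemma 4.5 gives the lower bound in the theorem.

**Step 4: the Ansatz.** Let $m_1=\pi/L$, and let $n$ be an integer nearest to $(m_*m_1)^{1/2}$. On the chain
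$$(n,m_1-m_0),\qquad(n,m_1),\qquad(n,m_1+m_0)$$
we have $\beta=1+O(h^{1/4})$ and $c_k=3+O(h^{1/4})$. Take $x=(-1,\sqrt2,-1)$ on this chain, and extend it evenly in $n$ and in $m$. The four resulting chains do not interact, and the bracket in (4.14) equals
$$\big(\delta-K^2A+o(s)\big)\sum|x_k|^2 .$$
For $\delta=(K-\eta)s$, this is at most $-\eta s\sum|x_k|^2$ when $s$ is small. So (4.13) takes a negative value, and Lemmas 4.5 and 2.2 give the upper bound. Since $\eta$ was arbitrary, Theorem 3.2 is proved. ∎

### 4.7 Shells of revolution: the trivial branch and the stress tensor

We turn to Theorem 3.3, where $\|\rho\|_h$ may be large. Let $r=1+\mu f$ and $Y=re_r+ze_z$. Put $e(\phi)=\mathrm{sym}\nabla\phi$, and let $[\omega]$ be the matrix of $b\mapsto\omega\times b$. All fields live on the periodically extended shell.

For $\phi\in V_h$ and $\omega\in H^1(\mathbb T;\mathbb R^3)$, define
$$\mathcal N=\|\nabla\phi-[\omega]\|+h\|\omega\|_{H^1}.$$
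Korn's inequality on patches of diameter $h$, with a partition of unity, provides an $\omega$ such that
$$\|\nabla\phi-[\omega]\|+h\|\nabla\omega\|\lesssim\|e(\phi)\|;$$
see [4, 14]. Suppose that $\langle\mathrm{curl}\,\phi\cdot e_z\rangle=0$. By parity, the whole skew part of $\nabla\phi$ then has mean zero. Poincaré's inequality gives, for this $\omega$,
$$\mathcal N\lesssim\|e(\phi)\|.\tag{4.15}$$

For any pair $(\phi,\omega)$, the average $\bar\phi$ of $\phi$ over $t$ satisfies
$$\partial_i\bar\phi=\omega\times\partial_iY+g_i,\qquad\|g_i\|\lesssim\mathcal N.\tag{4.16}$$
In cylindrical components,
$$\omega\times\partial_1Y=r(\omega_re_z-\omega_ze_r),\qquad\omega\times\partial_2Y=\omega_\theta e_r-(\omega_r-r'\omega_z)e_\theta-r'\omega_\theta e_z.\tag{4.17}$$

For an axisymmetric deformation $y=\bar r(z,t)e_r+\bar z(z,t)e_z$, define the symmetric tensor
$$\sigma[y]=-\frac1{\det\nabla\Theta}\bigg(\frac{\partial_2\Theta\otimes\partial_2\Theta}{\partial_2\bar z}+\frac1{\bar r}\,\partial_2\Big(\frac{\partial_2\bar r}{\partial_2\bar z}\Big)\,\partial_1\Theta\otimes\partial_1\Theta\bigg).$$
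This is the membrane stress of each layer $t=\mathrm{const}$. Integration by parts in $\theta$ and $z$ gives exactly
$$\int\nabla y\,\sigma[y]:\nabla\phi=0\qquad\text{for all }\phi\in V_h.\tag{4.18}$$
Let $\sigma_0$ be the value of $\sigma[y]$ at the identity.

**Lemma 4.6.** *There are $c_1>0$, $P=E+O(\mu)$, and a continuous path of equilibria $y_\lambda$, $0\le\lambda\le c_1h$, starting at the identity, such that*
$$\|\nabla y_\lambda-I\|_\infty\lesssim\lambda,\qquad\|S-\lambda P\sigma_0\|\lesssim\lambda h .$$

*Proof.* We first construct a smooth axisymmetric field $\mathbf u$ with $\mathbb Le(\mathbf u)=P\sigma_0$ on the mid-surface. The hoop strain $u_r/r$ determines $u_r$. The meridional strain $(r'u_r'+u_z')/(1+r'^2)$ then determines $u_z'$. We take $u_z(0)=0$ and choose $P$ so that $u_z(L)=-L$. Finally, we extend $\mathbf u$ affinely in $t$, choosing $\partial_t\mathbf u$ to match the remaining entries of the strain. All derivatives of $\mathbf u$ are bounded uniformly in $h$ and $\mu$.

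Let $\|g\|_*=\sum_{j\le2}h^j\|\nabla^jg\|$. The map $\bar y=x+\lambda\mathbf u$ satisfies (2.2). The symmetric tensor $\Delta=S(\bar y)-\lambda P\sigma[\bar y]$ satisfies
$$\|\Delta\|_*\lesssim\lambda h+\lambda^2\lesssim\lambda h .$$
By (4.18), $y=\bar y+\mathbf v$ is an equilibrium if
$$\int\mathbb Le(\mathbf v):\nabla\phi=-\int\big(\nabla\bar y\,\Delta+Q(\mathbf v)\big):\nabla\phi,\tag{4.19}$$
where $Q(\mathbf v)=W_F(\nabla\bar y+\nabla\mathbf v)-W_F(\nabla\bar y)-\mathbb L\nabla\mathbf v$.

We solve (4.19) among axisymmetric fields $\mathbf v\in V_h$ with $v_\theta=0$. By symmetry it suffices to test with such fields. For them, the hoop strain gives $\|v_r\|\lesssim\|e(\mathbf v)\|$, and the field $\omega$ in (4.15) satisfies $\|\omega_r\|+\|\omega_z\|\lesssim\|e(\mathbf v)\|$. By (4.16) and (4.17),
$$\|\omega_\theta\|^2=-\langle\bar v_r\,\partial_2\omega_\theta\rangle+O(\mathcal N\|\omega\|)\lesssim h^{-1}\|e(\mathbf v)\|^2 .$$
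Hence $\|\nabla\mathbf v\|\lesssim h^{-1/2}\|e(\mathbf v)\|$.

Consider the linear problem with right side $\int g:\nabla\phi$. On each patch of diameter $h$, subtract an infinitesimal rigid motion and apply the local $H^3$ estimate for the traction problem [1]. Summing over the patches and using the energy estimate, we get
$$\|e(\mathbf v)\|_*\lesssim\|\mathrm{sym}\,g\|_*+h^{-1/2}\|\mathrm{skew}\,g\|_*,\qquad\|\nabla\mathbf v\|_*\lesssim h^{-1/2}\|e(\mathbf v)\|_* .\tag{4.20}$$

Each patch has about $1/h$ disjoint rotated copies, and $H^2$ is an algebra on a patch. Axisymmetric fields therefore satisfy
$$\|g\|_\infty\lesssim h^{-1/2}\|g\|_*,\qquad\|gg'\|_*\lesssim h^{-1/2}\|g\|_*\|g'\|_* .$$
On the ball $\|e(\mathbf v)\|_*\le M\lambda h$, with $M\ge1$, we thus have $h^{-1/2}\|\nabla\mathbf v\|_*\lesssim M\lambda$ and
$$\|Q(\mathbf v)-Q(\mathbf v')\|_*\lesssim M\lambda\|\nabla(\mathbf v-\mathbf v')\|_* .$$
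By (4.20), the solution map of (4.19) has Lipschitz constant $O(M\lambda/h)$ on this ball. It sends $0$ to a field of size $O(\lambda h)$, because the skew part of $\nabla\bar y\,\Delta$ is $O(\lambda^2h)$. For $M$ large and $c_1$ small it is a contraction of the ball.

The stated bounds follow from $S=\mathbb Le(y-x)+O(|\nabla y-I|^2)$. ∎

### 4.8 Shells of revolution: Korn's inequalities

**Lemma 4.7.** *For $0\le\lambda\le c_1h$ and every pair $(\phi,\omega)$,*
$$\frac{\delta^2\mathcal E(y_\lambda;\phi)}{|\Omega|}=\langle\mathbb Le(\phi):e(\phi)\rangle-\lambda P'\big\langle(2+r'^2)\omega_\theta^2+rr''\omega_r^2\big\rangle+O(\lambda/h)\,\mathcal N^2,\tag{4.21}$$
*where $P'\sim1$ is a positive constant. Moreover,*
$$\|\omega_\theta\|^2+\|\omega_r\|^2\lesssim\frac{h+\mu^2}{h^2}\,\mathcal N^2.\tag{4.22}$$

*Proof.* We have $\|e(\phi)\|\le\mathcal N$ and $\|\nabla\phi\|+\|\omega\|_{L^4}\lesssim\mathcal N/h$. By Lemma 4.6, each of the following changes in (2.1) costs $O(\lambda/h)\mathcal N^2$:

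- replacing the first term by $\mathbb Le(\phi):e(\phi)$;
- replacing $\nabla\phi$ by $[\omega]$ in the second term;
- then replacing $S$ by the mid-surface value of $\lambda P\sigma_0$, using the $L^4$ bound on $\omega$.

The second term becomes $-\lambda P'T$, where by (4.17)
$$T=\big\langle(1+r'^2)\omega_\theta^2+(\omega_r-r'\omega_z)^2+rr''(\omega_r^2+\omega_z^2)\big\rangle .$$

Cross differentiation of (4.16) shows that the following three expressions are $O(\mathcal N)$ in $H^{-1}(\mathbb T)$:
$$\text{(a) }\ \partial_1\omega_\theta+\omega_r+r\partial_2\omega_z,\qquad\text{(b) }\ \omega_\theta-\partial_1(\omega_r-r'\omega_z),\qquad\text{(c) }\ r'\partial_1\omega_\theta+\partial_2(r\omega_r).$$
Write $\approx$ for equality up to $O(\mathcal N^2/h)$, and set
$$\mathcal I=\langle r'\omega_z\,\partial_1\omega_\theta\rangle=-\langle r'\omega_\theta\,\partial_1\omega_z\rangle .$$

Testing (c) with $\omega_z$ gives $\langle r\omega_r\partial_2\omega_z\rangle\approx\mathcal I$. Testing (a) with $\omega_r$ then gives $-\langle\omega_r\partial_1\omega_\theta\rangle\approx\|\omega_r\|^2+\mathcal I$. Testing (b) with $\omega_\theta$ now yields
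$$\|\omega_\theta\|^2\approx\|\omega_r\|^2+2\mathcal I.\tag{4.23}$$
Finally, testing (a) with $r'\omega_z$ gives
$$\langle(r'^2+rr'')\omega_z^2\rangle\approx2\mathcal I+2\langle r'\omega_r\omega_z\rangle .$$
Substituting the last two identities into $T$ proves (4.21).

For (4.22), the vertical components of (4.16) read
$$\partial_1\bar\phi_z=r\omega_r+O(\mathcal N),\qquad\partial_2\bar\phi_z=-r'\omega_\theta+O(\mathcal N),$$
with errors in $L^2$. Since $\bar\phi_z$ vanishes at $z=0$, we get $\|\bar\phi_z\|\lesssim\mu\|\omega_\theta\|+\mathcal N$. Also $\langle r\omega_r^2\rangle\approx-\langle\bar\phi_z\,\partial_1\omega_r\rangle$. Hence
$$\|\omega_r\|^2+|\mathcal I|\lesssim\mu\|\omega_\theta\|\,\mathcal N/h+\mathcal N^2/h .$$
Together with (4.23) and Young's inequality, this gives (4.22). ∎

*Proof of Theorem 3.3(i).* Consider the $\phi\in V_h$ for which $\phi_x$, $\phi_y$ and $\mathrm{curl}\,\phi\cdot e_z$ have mean zero. This is a closed subspace of codimension three, on which $\|e(\phi)\|$ is equivalent to the $H^1$ norm for fixed $h$. By (4.15) and Lemma 4.7,
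$$\frac{\delta^2\mathcal E(y_\lambda;\phi)}{|\Omega|}\ge\Big(c-C\lambda\,\frac{h+\mu^2}{h^2}\Big)\|e(\phi)\|^2 .$$
So $y_\lambda$ is stable for $\lambda\le c'h^2/(h+\mu^2)$. ∎

### 4.9 The Ansätze

Let $n\ge2$ be an integer and put $\zeta^2=(n^2-1)\mu$. Suppose that $\zeta\gtrsim1$. Let $b(z)$ be even and $2L$-periodic, with
$$|b^{(j)}|\lesssim\zeta^j\quad(j\le2),\qquad\|b'\|\gtrsim\zeta.\tag{4.24}$$
Put $b_*=rb'+\zeta^2f'b$, and define
$$\varphi=-nb\cos n\theta\;e_r+b\sin n\theta\;e_\theta+\frac{b_*}{n}\cos n\theta\;e_z,$$
$$\omega=-\frac{b_*}r\sin n\theta\;e_r-nb'\cos n\theta\;e_\theta-\frac{(n^2-1)b}{r}\sin n\theta\;e_z .$$
A direct computation with (4.17) gives
$$\partial_1\varphi=\omega\times\partial_1Y,\qquad\partial_2\varphi=\omega\times\partial_2Y+\frac1n\big(rb''+\zeta^2f''b\big)\cos n\theta\;e_z .$$

The field $\phi=\varphi+t\,\omega\times\mathbf d$ belongs to $V_h$. Since $\zeta\lesssim n$, we have $\|\omega\|_{H^1}\lesssim n^3$, and so
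$$\mathcal N^2\lesssim n^{-2}\|rb''+\zeta^2f''b\|^2+h^2n^6 .$$
Moreover, $\|\omega_\theta\|^2\gtrsim n^2\zeta^2$, while $|\langle rr''\omega_r^2\rangle|\lesssim\mu\zeta^4\le\mu^2n^2\zeta^2$. For small $\mu_0$, the right side of (4.21) is therefore at most $C\mathcal N^2-c\lambda n^2\zeta^2$. Lemma 2.2 gives
$$\lambda(h,\mu f)\le C\,\frac{n^{-2}\|rb''+\zeta^2f''b\|^2+h^2n^6}{n^2\zeta^2},\tag{4.25}$$
provided that the right side does not exceed $c_1h$.

Since $f$ is even, periodic and nonconstant, $f''>0$ on some closed interval $I_0\subset(0,L)$.

*Proof of Theorem 3.3(ii).* Fix a nonzero smooth cutoff $\eta$ supported in $I_0$, and take on $(0,L)$
$$b(z)=\eta(z)\cos\Big(\zeta\int^z\sqrt{f''/r}\,\Big).$$
For large $\zeta$, (4.24) holds and $rb''+\zeta^2f''b=O(\zeta)$. The right side of (4.25) is then $O(n^{-4}+h^2n^2/\mu)$.

Choose $n\sim(\mu/h^2)^{1/6}$. Then $\zeta^2\sim(\mu^2/h)^{2/3}$, and the bound is of order
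$$h^{4/3}\mu^{-2/3}=h\,(h/\mu^2)^{1/3}.$$
If $\mu\ge C\sqrt h$ with $C$ large, then $\zeta$ is large and the bound is below $c_1h$, as required. ∎

*Proof of Theorem 3.3(iii).* Fix a large $n$, regard $\zeta$ as a parameter, and set $\mu=\zeta^2/(n^2-1)$. Let $b$ solve
$$rb''+\zeta^2f''b=0,\qquad b(0)=1,\quad b'(0)=0 .$$
Let $\vartheta(z)$ be the continuous angle for which $(b,b')$ is a positive multiple of $(\sin\vartheta,\cos\vartheta)$, with $\vartheta(0)=\pi/2$.

For $\zeta=0$ we have $\vartheta(L)=\pi/2$. By Sturm's comparison theorem on $I_0$, there is a value $\zeta_1$, independent of large $n$, for which $b$ has two zeros in $(0,L)$. For this value $\vartheta(L)>2\pi$. By continuity, some $\zeta_n\in(0,\zeta_1)$ gives $\vartheta(L)=3\pi/2$, that is, $b'(L)=0$ and $b(L)<0$.

This solution is even and $2L$-periodic, and it satisfies $\|b'\|\ge1/L$. Also $\zeta_n\gtrsim1$, because $b$ stays close to $1$ when $\zeta$ is small. Thus (4.24) holds, and
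$$\mu_n=\frac{\zeta_n^2}{n^2-1}\sim n^{-2}.$$
The first term in (4.25) vanishes, so
$$\lambda(h,\mu_nf)\lesssim h^2n^4\sim h^2/\mu_n^2\qquad\text{whenever }\mu_n\ge C\sqrt h .$$
Part (i) gives the matching lower bound. ∎
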